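\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\TT}{\mathfrak T}
\newcommand{\paral}{/\kern-0.55ex/}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\image}{Image}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{De Rham and Hodge theorems for Brownian loop spaces over all compact simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
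\maketitle

\begin{abstract}
We study the based and free loop spaces of a compact simply connected Riemannian manifold, realised by an It\^o map as submanifolds of Wiener space with their pinned measures. For every $p>1$, the forms with finite moments of all orders below $p$ are shown to compute the real cohomology of the loop space. We deduce that the $L^2$ Hodge theorem holds in every degree, with a spectral gap, after a conformal change of the Cameron--Martin metric. The conformal factor has all moments and equals $1$ off a set of arbitrarily small measure. No curvature condition is imposed, and by an example of Eberle the factor cannot in general be omitted. The main step shows that the end-point map is a locally trivial fibration whose trivialisations lose arbitrarily little integrability.
\end{abstract}
\textbf{Keywords:} loop space, $L^2$ harmonic forms, Hodge theorem, $L^p$ cohomology, pinned Wiener measure, It\^o map, rough paths, spectral gap.\\
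\textbf{MSC2020:} 58J65, 60H07, 58A12, 58A14, 60L20, 55P35.

\section{Introduction}
\paragraph{A.}
On a compact Riemannian manifold the harmonic forms compute the real cohomology. Since the work of Gross \cite{Gr} it has been hoped that this remains true in infinite dimensions, with a Wiener measure in place of the volume and with derivatives taken in Cameron--Martin directions. Based path spaces are contractible, so there one expects a vanishing theorem. This was proved by Shigekawa \cite{Sh} for Wiener space and by Fang and Franchi \cite{FF1} for path groups. Elworthy and Yang \cite{EY} proved it for one-forms on the path space of any compact manifold, in the theory of Elworthy and Li \cite{EL}.

The real test is a loop space, which has cohomology to be found. Here there is an analytic obstacle. Eberle \cite{Eb} constructed compact simply connected manifolds for which the Laplacian on the loop space has no spectral gap, even on functions. One therefore has to ask what form of the Hodge theorem can hold for all such manifolds. We show that, in every degree, the obstacle amounts to an arbitrarily small loss of integrability, and that a small conformal change of metric removes it.

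\paragraph{B.}
Let $M$ be a compact, connected and simply connected Riemannian manifold. Choose a smooth bundle map $X:M\times\R^k\to TM$ with $X(x)X(x)^*=\mathrm{Id}$, and consider
\begin{equation}\label{sde}
d\sigma_t=X(\sigma_t)\circ dw_t,\qquad \sigma_0=x,\quad 0\le t\le1,
\end{equation}
on the Wiener space $(W,H,\gamma)$ of $\R^k$. The main example is the gradient system of an isometric embedding, for which $\sigma$ is a Brownian motion. Set
\[
E=M\times W,\qquad B=M\times M,\qquad F:E\to B,\quad F(x,w)=(\sigma_0,\sigma_1).
\]
For $U\subset B$ write $E_U=F^{-1}(U)$, and let $P_U$ be the space of continuous paths in $M$ whose pair of end points lies in $U$.

Fix a compact, connected and simply connected submanifold $N\subset B$. The set $E_N$ is a finite codimensional submanifold of $E$. It has tangent spaces $(dF)^{-1}TN\subset T_xM\oplus H$, with the induced inner product, and a finite measure $\nu_N$. Two cases are of most interest. If $N=\{(x_0,x_0)\}$, then $P_N$ is the based loop space. If $N$ is the diagonal, then $P_N$ is the free loop space. When $\sigma$ is a Brownian motion, the It\^o map sends $\nu_N$ to a multiple of the Brownian bridge measure or of the Bismut measure, respectively.

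A $q$-form on $E_N$ is a measurable field of alternating Hilbert--Schmidt $q$-linear forms on the tangent spaces, and $d$ denotes the weak exterior derivative. Precise definitions are in Section \ref{sec:ito}.

\paragraph{C.}
Write $L^{p-}=\bigcap_{p'<p}L^{p'}$. Our de Rham theorem, Theorem \ref{th:dR}, states that for all $q$ and all $1<p\le\infty$,
\[
\frac{\{q\text{-forms }\phi\in L^{p-}:\ d\phi=0\}}{\{d\psi\in L^{p-}:\ \psi\in L^{p-}\}}\ \cong\ H^q(P_N;\R).
\]
The main result, Theorem \ref{th:main}, is an exact $L^2$ statement. There is a function $c\ge1$ on $E_N$, with all moments and equal to $1$ off a set of arbitrarily small measure, with the following property. Keep the measure $\nu_N$, and divide the inner product on the tangent spaces by $c$. Then the resulting Hodge Laplacian $\Delta_c$ has a spectral gap in each degree, and
\[
\ker\Delta_c^q\cong H^q(P_N;\R),\qquad q=0,1,2,\dots
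\]
One function $c$ serves for all degrees. For the unmodified Laplacian, Theorem \ref{th:plain} attaches to each cohomology class a distinguished harmonic representative. It also shows that a harmonic form lying in some $L^p$ with $p>2$ vanishes if its class does.

\paragraph{D.}
The proof compares $E\to B$ with the fibration $P_B\to B$. This requires moving the end points of a path at a controlled cost. The usual Malliavin lift of a vector field is not suitable, since it involves the derivative flow, which need not have exponential moments. The flows of Driver \cite{Dr} have good densities, but they rotate the noise and so are not Cameron--Martin transformations.

We rotate only finitely many increments of the noise. Their number $\ell$ depends on the path. The resulting flows distort both the metric and the measure by at most $\exp(C\ell^{2/3})$, whereas $\{\ell\ge m\}$ has measure at most $C\exp(-m^{7/9}/C)$. Every distortion therefore has all moments. A sheaf argument then gives the de Rham theorem, and a factorisation argument converts the small losses of integrability into one conformal factor.

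\subsection{Earlier work; other approaches}
Calculus on submanifolds of Wiener space was developed in \cite{AV,KS}, among other papers. For a compact Lie group with an invariant frame $X$, the based submanifold is isomorphic to the loop group, whose de Rham complex was constructed by Fang and Franchi \cite{FF2}; see \cite{Ai}.

The closest work is that of Kusuoka \cite{Ku1,Ku2}, on $E_N$ for based loops and gradient systems; there is an account in \cite[Section 2]{Ai}. He announced that a complex of \emph{locally} Sobolev forms computes the cohomology. He also announced that the harmonic forms map onto the cohomology, injectively in degrees $0$ and $1$. Parts (i) and (iii) of Theorem \ref{th:plain} recover this last statement for the weak derivative. Aida \cite{Ai} proved that simply connected compact groups have no harmonic one-forms on their loop groups. His use of rough paths, Besov norms and a retraction onto the submanifold is a precursor of Sections \ref{sec:ito} and \ref{sec:lift}. We know of no published Hodge isomorphism for these spaces in degrees above one.

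L\'eandre \cite{Le1,Le2} computed a Sobolev cohomology of the based loop space by means of Driver's flow and stochastic Chen forms. The idea of transporting fibres and then appealing to the topology of the path fibration is his. His forms have all moments and regular kernels, and his theory has no Hodge Laplacian.

The scope of our results should be made clear. They concern the submanifold model, and we prove nothing about the intrinsic higher order forms of \cite{EL}. Also, the factor $c$ is only measurable, and we have no formula for it.

\section{It\^o maps and the submanifolds $E_N$}\label{sec:ito}
The letters $m,m'$ denote powers of $2$. Constants $C$ may depend on $M$, $X$ and on data fixed in the context, but never on $m$ or on the path.

\paragraph{A.}
Let $H_m\subset H$ consist of the paths that are linear on each interval $[j/m,(j+1)/m]$, and let $w^{(m)}\in H_m$ be the polygonal approximation of $w$. The paths $w^{(m)}$ and $w-w^{(m)}$ are independent, with laws $\gamma_m$ and $\gamma_m^\perp$. A function is \emph{smooth along $H$} if it is smooth on each set $M\times(w+H_m)$. For a geometric rough path $\mathbf u=(u,\mathbb U)$ on $[0,1]$, let $\|\mathbf u\|$ be its homogeneous $\frac7{20}$-H\"older norm, and put
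\[
\mathcal N(\mathbf u)=\iint_{s<t}\frac{|u_{s,t}|^{20}+|\mathbb U_{s,t}|^{10}}{(t-s)^9}\,ds\,dt .
\]
We use three facts from \cite[Chapters 9--11, 13 and Appendix A]{FV}.
\begin{itemize}
\item[(R1)] The set of $w$ for which the canonical lifts of $w^{(m)}$ converge in the $\frac9{20}$-H\"older rough path metric has full measure and is invariant under $H$. Call the limit $\mathbf w$. The lift of $w+h$ is the Young translate of $\mathbf w$. Solving (\ref{sde}) along $\mathbf w$ gives a version of the Stratonovich solution, and we always use this version.
\item[(R2)] The solution of a rough differential equation on $M$ with smooth coefficients depends smoothly on the starting point, on finite dimensional parameters, and on translations of the driver by $H$. Its derivatives of each order are bounded when $\|\mathbf u\|$ and the parameters are bounded.
\item[(R3)] $\|\mathbf u\|\le C\mathcal N(\mathbf u)^{1/20}$.
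\end{itemize}

\paragraph{B.}
Let $\mathbf w_{m,j}$ be the restriction of $\mathbf w$ to $[j/m,(j+1)/m]$, reparametrised linearly by $[0,1]$ with no rescaling in space. The same operation on $h\in H$ gives a path whose $H$-norm we denote by $|h|_{m,j}$. Thus $\sum_j|h|_{m,j}^2=m^{-1}|h|^2$. Define
\begin{gather*}
\rho_{m,j}=\big(m^{-10}+\mathcal N(\mathbf w_{m,j})\big)^{1/20},\qquad
r_m=\Big(\sum_{j=0}^{m-1}\rho_{m,j}^3\Big)^{1/3},\\
a_m=m^{-1/72}\sum_{m'\ge m}(m')^{1/8}r_{m'},
\end{gather*}
and put $\lambda=2^{1/72}$. Note that $\rho_{m,j}\ge m^{-1/2}$. We write $\rho_j$ when $m$ is understood.

\begin{lemma}\label{le:scale}
\textup{(i)} The paths in \textup{(R1)} with $a_1<\infty$ form an $H$-invariant set of full measure. On this set $r_m$ and $a_m$ are smooth along $H$, and
\begin{equation}\label{Da}
|D_hr_m|\le C\Big(\sum_j|h|_{m,j}^3\Big)^{1/3},\qquad |D_ha_m|\le Cm^{-7/18}|h|.
\end{equation}
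\textup{(ii)} We have $a_{2m}\le a_m/\lambda$ and $\gamma(a_m\ge1)\le C\exp(-m^{7/9}/C)$.\\
\textup{(iii)} If $a_m<2$, then $\max_j\rho_j\le r_m\le2m^{-1/9}$, and
\begin{equation}\label{sums}
\sum_j\rho_j\le 2m^{5/9},\qquad \sum_j\rho_j^2\le4m^{1/9},\qquad m\sum_j\rho_j^3\le8m^{2/3}.
\end{equation}
\end{lemma}
\begin{proof}
Translation by $h$ adds $h_{s,t}$ to $u_{s,t}$. To $\mathbb U_{s,t}$ it adds two cross integrals, bounded by $C\|\mathbf u\||h|(t-s)^{17/20}$, and a term bounded by $|h|^2(t-s)$. Hence $\mathcal N$ of the translate is a polynomial in $h$. By (R3) and H\"older's inequality, its part of degree $i$ is at most $C\mathcal N(\mathbf u)^{1-i/20}|h|^i$. It follows that
\[
|D_h^i\rho_{m,j}|\le C_i\,\rho_{m,j}^{1-i}\,|h|_{m,j}^i .
\]
The case $i=1$ gives the first bound in (\ref{Da}). That bound is at most $Cm^{-1/2}|h|$, and summation gives the second bound and the $H$-invariance. Since $|h|_{m,j}\le\rho_{m,j}|h|$, we also have $|D_h^ir_m|\le C_ir_m|h|^i$. The series for $a_m$ may therefore be differentiated term by term.

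Brownian scaling gives $\E r_m\le Cm^{-1/6}$, and so $\E a_m\le Cm^{-1/18}$. This completes (i). With (\ref{Da}) and Gaussian concentration it also gives the tail bound in (ii). The remaining assertions follow from the definition of $a_m$ and H\"older's inequality.
\end{proof}
From now on $W$ denotes the set in part (i).

\paragraph{C.}
We next examine one step of the equation. Let $\mathbf b$ be a geometric rough path on $[0,1]$ with total increment zero, and let $z\in\R^k$. Denote by $\Phi(x,z,\mathbf b)$ the solution of (\ref{sde}) at time $1$, driven by the translate of $\mathbf b$ by $t\mapsto tz$. When $\Phi$ is near $x$, let $P:T_xM\to T_\Phi M$ be parallel translation along the short geodesic.

\begin{lemma}\label{le:step}
Suppose that $\rho=|z|+\|\mathbf b\|$ is sufficiently small. Then $\mathrm{dist}(x,\Phi)\le C\rho$ and $|\partial_x\Phi|\le1+C\rho$. There are a smooth bundle map $A:TM\to\mathfrak{so}(k)$ and linear maps $R,R':T_xM\to\R^k$, depending on $(x,z,\mathbf b)$, such that
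\begin{equation}\label{step}
\partial_x\Phi\,v+\partial_z\Phi\big(A(v)z+Rv+R'v'\big)=P(v+v'),\qquad v,v'\in T_xM .
\end{equation}
The maps $R,R'$ are smooth in $x$, in $z$ and under translation of $\mathbf b$ by paths $h\in H$ with $h_1=0$. They and their first derivatives in these variables are bounded. Moreover
\[
|R|+|\nabla_xR|\le C\rho^2,\qquad|\partial_zR|\le C\rho .
\]
\end{lemma}
\begin{proof}
Write $\mathbf b$ as the dilation by $s=\|\mathbf b\|$ of some $\hat{\mathbf b}$ with $\|\hat{\mathbf b}\|\le1$. Then $\Phi$ is obtained by solving $d\sigma=X(\sigma)z\,dt+sX(\sigma)\,d\hat{\mathbf b}$. By (R2) it is smooth in $(x,z,s)$, with bounds uniform in $\hat{\mathbf b}$. At $(z,s)=(0,0)$ we have $\Phi=x$ and $\partial_z\Phi=X(x)$. We also have $\partial_s\Phi=0$ there, because $\hat{\mathbf b}$ has increment zero. Put $L=P^{-1}\partial_z\Phi$ and $J=P^{-1}\partial_x\Phi$. Taylor's theorem gives
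\[
L=X(x)+O(\rho),\qquad Jv=v+(\nabla_vX)z+O(\rho^2)|v| .
\]
Let $\Xi=\nabla_vX$. Differentiating $XX^*=\mathrm{Id}$ gives $\Xi X^*+X\Xi^*=0$. Hence
\[
A(v)=\Xi^*X-X^*\Xi-X^*X\Xi^*X
\]
is skew-symmetric, and $XA(v)=-\Xi$. Set
\[
R'=L^*(LL^*)^{-1},\qquad Rv=R'\big(v-Jv-LA(v)z\big).
\]
Then (\ref{step}) holds. For every $x$, the map $R$ vanishes to second order at $(z,s)=(0,0)$. The estimates follow from this and (R2).
\end{proof}

For $(x,w)\in E$ put $x_j=\sigma_{j/m}$ and $z_j=w_{(j+1)/m}-w_{j/m}$. Let $\mathbf b_j$ be the translate of $\mathbf w_{m,j}$ by $t\mapsto-tz_j$. It is unchanged when an element of $H_m$ is added to $w$. We have
\[
x_{j+1}=\Phi(x_j,z_j,\mathbf b_j),\qquad|z_j|+\|\mathbf b_j\|\le C\rho_j .
\]
Fix $m_0\ge2$ so large that Lemma \ref{le:step} applies to every step whenever $m\ge m_0$ and $a_m<2$. Define the \emph{level} of a path by
\[
\ell(w)=\min\{m\ge m_0:a_m(w)<1\}.
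\]
It is finite by Lemma \ref{le:scale}(ii). For $m\ge m_0$ set $G_m=\{\ell\le m\}=\{a_m<1\}\subset E$.

\paragraph{D.}
An \emph{$m$-slice} is a set $\Sigma=(M\times(w+H_m))\cap G_m$. It is a finite dimensional manifold, on which $F$ is a smooth submersion because $\partial_z\Phi$ is onto. Dividing the density $\vol\otimes\gamma_m$ by $F^*\vol_B$ gives a smooth positive density on each $\Sigma\cap E_b$, $b\in B$. Integrating over the slices with respect to $\gamma_m^\perp$ gives a measure on $G_m\cap E_b$. By Fubini's theorem these measures are consistent as $m$ increases, and so they define a measure $\nu_b$ on $E_b$. We put $\nu_N=\int_N\nu_b\,d\vol_N(b)$. In particular $\nu_B=\vol\otimes\gamma$. Corollary \ref{co:tail} below identifies the $\nu_b$ with the usual pinned measures.

The tangent spaces of the manifolds $\Sigma\cap E_N$ through a point have dense union in the tangent space of $E_N$. For integrable forms $\phi,\psi$ on $E_N$, we write $d\phi=\psi$ if this equation holds in the sense of distributions on $\Sigma\cap E_N$, for every $m$ and $\gamma_m^\perp$-almost every $m$-slice $\Sigma$. This determines $\psi$. The operator $d$ is closed in $L^1$, satisfies $d^2=0$, and obeys the Leibniz rule when the products involved are integrable. The same definition applies over open subsets of $N$ or $B$, and on products $Q\times E_b$ with $Q$ open in a Euclidean space.

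A weak exterior derivative commutes with restriction to almost every fibre of a submersion. Consequently, to verify $d\phi=\psi$ on the $m$-slices, it is enough to verify it on $\Sigma'\cap G_m$ for almost every $m'$-slice $\Sigma'$, with some $m'\ge m$. For the same reason, on $E$ itself the equation holds on the whole of almost every $M\times(w+H_m)$.

\section{Lifting vector fields through the end-point map}\label{sec:lift}
Fix a smooth vector field $V=(V_0,V_1)$ on $B$, with flow $\varphi_s$.

\subsection{The lift at a fixed mesh}
Suppose that $m\ge m_0$ and $a_m<2$. Let $\paral_j:T_{x_0}M\to T_{x_j}M$ be parallel translation along the broken geodesic through $x_0,\dots,x_j$. With $V$ evaluated at $(x_0,x_m)$, put
\begin{gather*}
\eta_j=\paral_j\Big(V_0+\frac jm\big(\paral_m^{-1}V_1-V_0\big)\Big),\qquad
\eta_j'=\frac1m\paral_j\big(\paral_m^{-1}V_1-V_0\big),\\
\zeta_j=A(\eta_j)z_j+R\eta_j+R'\eta_j' ,
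\end{gather*}
where $R,R'$ are evaluated at $(x_j,z_j,\mathbf b_j)$. Let $g^m\in H_m$ have increments $\zeta_j$, and define $\xi^m=(\eta_0,g^m)$. This vector field is smooth along $H$. By (\ref{step}) and induction, $dx_j(\xi^m)=\eta_j$. By this and (\ref{sums}),
\begin{equation}\label{size}
dF(\xi^m)=V\circ F,\qquad|\eta_j|\le C,\qquad|\zeta_j|\le C\rho_j,\qquad|\xi^m|\le Cm^{5/9}.
\end{equation}

For a tangent vector $u=(v_0,h)$ to $E$, write $v_j=dx_j(u)$ and
\[
[u]_m=\max_j|v_j|+m^{-1/2}|h| .
\]
This norm is defined for every $m$. When $m\ge m_0$ and $a_m<2$, Lemma \ref{le:step} and (R2) give
\begin{equation}\label{rec}
|v_{j+1}|\le(1+C\rho_j)|v_j|+C|h|_{m,j},
\end{equation}
and hence
\begin{equation}\label{norms}
m^{-1/2}|u|\le[u]_m\le\exp(Cm^{5/9})|u| .
\end{equation}
In particular $|dF|\le\exp(C\ell^{2/3})$ everywhere.

\begin{lemma}\label{le:lift}
Let $\Div$ denote divergence with respect to $\vol\otimes\gamma_m$. On $\{a_m<2\}$,
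\[
|\Div\xi^m|\le Cm^{2/3},\qquad
\max_j|\nabla_u\eta_j|+m^{-1/2}|D_ug^m|\le Cm^{2/3}[u]_m .
\]
\end{lemma}
\begin{proof}
The covariant derivative of parallel translation along a short geodesic, taken with respect to the end points, is bounded by a constant times the length. Therefore
\begin{equation}\label{hol}
|\nabla_u\paral_j|\le C\Big(\sum_i\rho_i\Big)\max_i|v_i|\le Cm^{5/9}\max_i|v_i| .
\end{equation}
This gives $|\nabla_u\eta_j|+m|\nabla_u\eta_j'|\le Cm^{5/9}[u]_m$. Differentiating $\zeta_j$ and using Lemma \ref{le:step}, we find
\[
|D_u\zeta_j|\le C|h|_{m,j}+C\rho_jm^{5/9}[u]_m .
\]
By (\ref{sums}),
\[
m^{-1/2}|D_ug^m|=\Big(\sum_j|D_u\zeta_j|^2\Big)^{1/2}\le Cm^{11/18}[u]_m .
\]
This proves the second estimate.

For the divergence, first replace $V_0$ and $\paral_m^{-1}V_1-V_0$ in the construction by $Y(x_0)$ and $Y'(x_0)$, where $Y,Y'$ are fixed smooth vector fields on $M$. Call the resulting field \emph{basic}. For a basic field, $\eta_j$ and $\eta_j'$ do not depend on $z_j$, and the divergence is
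\[
\Div_MY+\sum_j\big(\tr\partial_{z_j}\zeta_j-m\langle z_j,\zeta_j\rangle\big).
\]
Since $A(\eta_j)$ is skew-symmetric, it contributes to neither term in the sum. What remains is at most
\[
C+C\sum_j\big(\rho_j+m\rho_j^3\big)\le Cm^{2/3}.
\]
Finally, expand $V_0$ and $\paral_m^{-1}V_1-V_0$ using the identity $v=X(x_0)X(x_0)^*v$. This writes $\xi^m$ as a combination of $2k$ basic fields with bounded coefficients. The variations $dx_j$ of a basic field are bounded. So by (\ref{hol}), the derivatives of the coefficients along the basic fields are at most $Cm^{5/9}$.
\end{proof}

\subsection{The lifted flow}
Take a smooth non-increasing function $\vartheta$ equal to $1$ on $[0,1]$ and to $0$ on $[\lambda,\infty)$. Put $\chi_{m_0}=\vartheta(a_{m_0})$, and $\chi_m=\vartheta(a_m)-\vartheta(a_{m/2})$ for $m>m_0$. By Lemma \ref{le:scale}(ii), the $\chi_m$ form a partition of unity, locally finite along $H$.

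Call $m$ \emph{active} at a point if $\chi_m$ or $d\chi_m$ is non-zero there. An active $m$ belongs to $\{\ell/2,\ell\}$ and satisfies $a_m<2$. Hence
\[
\xi=\sum_m\chi_m\xi^m
\]
is smooth along $H$, and $dF(\xi)=V\circ F$. On $G_m$ it is tangent to the $m$-slices.

\begin{proposition}\label{pr:flow}
The field $\xi$ generates a flow $\Theta_s$ on all of $E$, with $F\circ\Theta_s=\varphi_s\circ F$. For $s$ in a bounded interval the following hold.
\begin{itemize}
\item[\textup{(i)}] $\ell/C\le\ell\circ\Theta_s\le C\ell$. If $\Sigma'$ is an $m'$-slice with $m'\ge Cm$, then $\Theta_s$ maps $\Sigma'\cap G_m$ diffeomorphically onto an open subset of $\Sigma'$.
\item[\textup{(ii)}] The operator norm of $d\Theta_s$ is at most $\exp(C\ell^{2/3})$.
\item[\textup{(iii)}] For every $b\in B$, the measure $\Theta_s^*\nu_{\varphi_s(b)}$ has a density with respect to $\nu_b$ whose logarithm is at most $C\ell^{2/3}$ in absolute value.
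\end{itemize}
\end{proposition}
\begin{proof}
(i) We claim that $|\xi a_m|\le C$ on $G_m$. Let $m_1\le m$ be active, and let $m'\ge m$. Each increment $\zeta_j$ of $g^{m_1}$ is divided equally among $m'/m_1$ intervals. So (\ref{Da}) and (\ref{size}) give
\[
|\xi^{m_1}r_{m'}|\le C(m_1/m')^{2/3}r_{m_1}\le C(m_1/m')^{2/3}m_1^{-1/9}.
\]
Summing over $m'$, we obtain $|\xi^{m_1}a_m|\le C(m_1/m)^{5/9}\le C$, as claimed.

A point of $G_m$ has $a_{2m}<1/\lambda$. On $G_{2m}$ the field $\xi$ is bounded and tangent to the $2m$-slices, and $|\xi a_{2m}|\le C$. The integral curve through the point therefore stays in a compact subset of its $2m$-slice for $|s|\le s_0$, where $s_0>0$ does not depend on $m$. Iterating, forwards and backwards in time, gives completeness and (i).

(ii) Fix a trajectory. By (i), there is $m_*$ such that every $m$ active along it satisfies $m_*\le m\le Cm_*$. At a point where $m$ is active, a bounded number of steps of (\ref{rec}) shows that $[\,\cdot\,]_m$ and $[\,\cdot\,]_{m_*}$ are equivalent, with uniform constants.

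Take $u$ tangent to some slice, and write $u_s=d\Theta_s(u)$, with $H$-component $h_s$. For $t$ a multiple of $1/m_*$, the variational equations are
\[
\frac D{ds}\,d\sigma_t(u_s)=\nabla_{u_s}\sum_m\chi_m\eta^m_{tm},\qquad
\frac d{ds}h_s=D_{u_s}\sum_m\chi_mg^m ,
\]
where $\eta^m_j$ is the vector $\eta_j$ at mesh $m$. By (\ref{Da}), $|d\chi_m(u_s)|\le Cm^{1/9}[u_s]_m$. With (\ref{size}) and Lemma \ref{le:lift}, this shows that $[u_s]_{m_*}$ grows at rate at most $Cm_*^{2/3}[u_s]_{m_*}$. Gronwall's lemma, and (\ref{norms}) at the two ends of the trajectory, give the bound for $u$. Such vectors $u$ are dense, and $d\Theta_s$ extends by continuity.

(iii) Work in an $m'$-slice as in (i). The divergence of $\xi^m$ for $\vol\otimes\gamma_{m'}$ is the same as for $\vol\otimes\gamma_m$. Also $|d\chi_m(\xi^m)|\le Cm^{1/6}$. Hence $|\Div\xi|\le C\ell^{2/3}$. Liouville's formula bounds the Jacobian of $\Theta_s$ on the slice. Dividing by the Jacobian of $\varphi_s$ gives the assertion for the densities on every fibre. Now integrate over the slices.
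\end{proof}

Given vector fields $V^1,\dots,V^l$ on $B$ and $t\in\R^l$, we write $\varphi_t=\varphi^1_{t_1}\circ\dots\circ\varphi^l_{t_l}$ for the composite of their flows, and $\Theta_t$ for the composite of the lifted flows.

\begin{corollary}\label{co:tail}
Uniformly in $b\in B$, we have $\nu_b(\ell\ge m)\le C\exp(-m^{7/9}/C)$. Consequently $\nu_N$ is finite, and $\exp(C\ell^{2/3})$ has all moments under $\nu_N$, for every $C$.
\end{corollary}
\begin{proof}
Choose fields that span $TB$. For $t$ in a small cube about $0$, Proposition \ref{pr:flow} gives
\[
\nu_b(\ell=m)\le\exp(Cm^{2/3})\,\nu_{\varphi_t(b)}(\ell\ge m/C).
\]
The image of Lebesgue measure on the cube under $t\mapsto\varphi_t(b)$ has a density bounded uniformly in $b$. Integrating over $t$, we bound the left side by $C\exp(Cm^{2/3})\gamma(\ell\ge m/C)$. Since $2/3<7/9$, Lemma \ref{le:scale}(ii) finishes the proof.
\end{proof}
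The same transport, with dominated convergence, shows that $b\mapsto\nu_b$ is weakly continuous. Thus it is the continuous disintegration of $\vol\otimes\gamma$, and $\nu_{(x,y)}$ is the usual measure $\delta_y(\sigma_1)\gamma$ of Malliavin calculus \cite{Su}.

\subsection{Local triviality}
Write $L^{1+}=\bigcup_{p>1}L^p$. A linear operator from the $L^{1+}$ forms of one degree on one of our spaces to forms on another is \emph{tame} if it is bounded from $L^p$ to $L^{p'}$ whenever $1<p'<p<\infty$. Compositions of tame operators are tame. Multiplication by $\exp(C\ell^{2/3})$ is tame, by Corollary \ref{co:tail} and H\"older's inequality.

Let $S$ be $B$ or $N$, and let $Q$ be a bounded open box of dimension $\dim S$. Suppose that $b\in S$, that $t:\overline Q\to\R^l$ is smooth, and that $\psi(y)=\varphi_{t(y)}(b)$ embeds $\overline Q$ in $S$. We then call
\[
\tau:Q\times E_b\to E_{\psi(Q)},\qquad\tau(y,e)=\Theta_{t(y)}(e),
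\]
a \emph{trivialisation} over $S$. Every point $b\in S$ lies under one: use $\dim S$ fields that are tangent to $S$ and independent at $b$.

\begin{lemma}\label{le:triv}
A trivialisation is bijective. Pull-back by $\tau$ and by $\tau^{-1}$ is tame and commutes with $d$. The same holds over any sub-box of $Q$.
\end{lemma}
\begin{proof}
The inverse is $e\mapsto(y,\Theta_{t(y)}^{-1}e)$, where $y=\psi^{-1}F(e)$. By the chain rule, Proposition \ref{pr:flow} and the bounds on $\xi$ and $dF$, the derivatives of $\tau$ and $\tau^{-1}$ have norm at most $\exp(C\ell^{2/3})$. Pull-back therefore multiplies the Hilbert--Schmidt norm of a $q$-form by at most $\exp(Cq\ell^{2/3})$. By Proposition \ref{pr:flow}(iii), $\tau^*\nu_S$ and $dy\otimes\nu_b$ differ by a factor between $\exp(\pm C\ell^{2/3})$. Tameness follows from H\"older's inequality.

On $G_m$, both maps restrict to diffeomorphisms between open subsets of corresponding $m'$-slices, for $m'\ge Cm$. So they commute with $d$, by the last paragraph of Section \ref{sec:ito}.
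\end{proof}

\section{Two Poincar\'e lemmas}
The identities in this section are asserted for forms $\phi$ with $\phi,d\phi\in L^{1+}$. They include the statement that the derivatives appearing in them exist.

\begin{lemma}\label{le:box}
Let $Q$ be a bounded open box and $\pi:Q\times E_b\to E_b$ the projection. There are operators $\Av$ and $K$, bounded on every $L^p$, such that
\[
\Av\pi^*=1,\qquad d\Av=\Av d,\qquad dK+Kd=1-\pi^*\Av .
\]
\end{lemma}
\begin{proof}
Let $y$ be one coordinate of $Q$, and write $\phi=\alpha+dy\wedge\beta$, where $\alpha$ and $\beta$ contain no $dy$. Let $\Av\phi$ be the mean of $\alpha$ in $y$. Let $K\phi$ be the primitive of $\beta$ in $y$ that has mean zero. After pairing with a test form in the other variables of a slice, the identities reduce to the fundamental theorem of calculus. Now remove the coordinates of $Q$ one at a time.
\end{proof}

The next lemma is Shigekawa's vanishing theorem \cite{Sh}, with the factor $M$ added. We include the proof because we need one operator that works for all $p$.

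\begin{lemma}\label{le:wiener}
On $E$ there is an operator $K_E$, bounded on $L^p$ for $1<p<\infty$ in each degree, such that $dK_E+K_Ed=1-\Pi$. Here $\Pi$ projects onto the pull-backs of the harmonic forms of $M$, and $\Pi d=0$.
\end{lemma}
\begin{proof}
Let $S_t\phi$ be the average over $w'$ of the pull-back of $\phi$ by
\[
(x,w)\mapsto\big(x,\,e^{-t}w+\sqrt{1-e^{-2t}}\,w'\big).
\]
Let $d_W$ be the part of $d$ in the $W$ variable, and $\delta$ its adjoint. On smooth cylindrical forms, $S_t$ is symmetric and commutes with $d$ and $d_W$, and $\frac d{dt}S_t=-(d\delta+\delta d)S_t$. The limit $S_\infty\phi$ is a form on $M$.

By Gaussian integration by parts, the $H$-derivative of a Mehler average is $e^{-t}(1-e^{-2t})^{-1/2}$ times the first chaos coefficient, in $w'$, of the integrand. Projection onto the first chaos is bounded from $L^p$ to $L^2$ for Hilbert space valued functions. So $d_WS_t$, and by duality $\delta S_t$, has norm at most $C_{p,q}\,e^{-t}(1-e^{-2t})^{-1/2}$ on $L^p$ forms of degree $q$. Put
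\[
K_E=\int_0^\infty\delta S_t\,dt+d_M^*\mathcal G\,S_\infty ,
\]
where $\mathcal G$ is the Green operator of $M$. This operator is bounded on $L^p$, and the identity holds on smooth compactly supported forms on $M\times H_m$.

Such forms are dense in the graph norm of $d$ on $L^p$. Indeed, restricting a form to $TM\oplus H_m$ and integrating over $\gamma_m^\perp$ commutes with $d$, and converges to the identity as $m\to\infty$. On $M\times H_m$ one can cut off and mollify. The identity extends because $d$ is closed.
\end{proof}

\section{A de Rham theorem}\label{sec:dR}
We shall need the result for several classes of coefficients, and so we first list the operators used in its proof.

\subsection{Admissible spaces}
Choose fields $V^1,\dots,V^l$ spanning $TB$. For $b\in N$, let $\mathcal V_b\subset\R^l$ be the orthogonal complement of the kernel of the induced surjection $\R^l\to T_bB/T_bN$. The map $(b,t)\mapsto\varphi_t(b)$ is a diffeomorphism from a neighbourhood of the zero section of the bundle $\mathcal V$ onto a neighbourhood $\mathcal U$ of $N$. Define a retraction $\mathbf r:E_{\mathcal U}\to E_N$ by
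\[
\mathbf r(\Theta_te)=e,\qquad e\in E_N,\quad t\in\mathcal V_{F(e)}\text{ small}.
\]
Cover $N$ by finitely many trivialisations $\tau':Q'\times E_b\to E_N$. Over each, choose a smooth frame $t(y',\cdot)$ of $\mathcal V$. For a small box $Q''$ about $0$,
\begin{equation}\label{tub}
\tau''(y',y'',e)=\Theta_{t(y',y'')}\tau'(y',e),\qquad y'\in Q',\ y''\in Q'',
\end{equation}
is a trivialisation over $B$, and $\mathbf r\tau''(y',y'',e)=\tau'(y',e)$. Add finitely many more trivialisations so as to cover $B$.

Let $\mathcal Y$ be the disjoint union of $E$, $E_N$ and the finitely many fibres $E_b$ used in these trivialisations. It is a finite measure space. Let $\TT$ consist of the following operators, in all degrees:
\begin{itemize}
\item multiplication by $\exp(j\ell^{2/3})$, for $j\in\mathbf N$;
\item the operator $K_E$;
\item for each chosen trivialisation and each sub-box with rational vertices, the operators $\pi^*$, $\Av$ and $K$ of Lemma \ref{le:box}, transported by the trivialisation;
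\item the operator $\mathbf r^*$ over each such sub-box in (\ref{tub}).
\end{itemize}
By restriction and extension by zero, we regard them all as acting on forms on $\mathcal Y$. Then $\TT$ is a countable family of tame operators.

Let $\EE$ be a vector space of functions on $\mathcal Y$, with $L^{\infty-}\subset\EE\subset L^{1+}$. Suppose that $f\in\EE$ whenever $|f|\le|g|$ for some $g\in\EE$. A form is said to lie in $\EE$ if its pointwise norm does. We call $\EE$ \emph{admissible} if every $T\in\TT$ maps forms in $\EE$ to forms in $\EE$. The spaces $L^{1+}$ and $L^{p-}$, $1<p\le\infty$, are admissible. We write $\EE(E_U)$ for the complex of forms $\phi$ on $E_U$ with $\phi,d\phi\in\EE$.

\subsection{Comparison with the path fibration}
We recall what is needed from \cite[Sections 11, 14 and 15]{FHT}. Let $\Omega$ denote the de Rham algebra. Restriction to the diagonal factors as
\[
\Omega(B)\longrightarrow\RR=\Omega(B)\otimes\Lambda Z\xrightarrow{\ \varpi\ }\Omega(M),
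\]
where $\RR$ is a relative Sullivan algebra, $Z$ is a graded vector space of finite type, and $\varpi$ is a quasi-isomorphism. The following hold.
\begin{itemize}
\item[(S1)] The functor $-\otimes_{\Omega(B)}\RR$ preserves quasi-isomorphisms.
\item[(S2)] Let $\A'\to\A$ be a surjective quasi-isomorphism of commutative differential graded algebras. Given a morphism $\RR\to\A$, any lift to $\A'$ of its restriction to $\Omega(B)$ extends to a lift on $\RR$.
\item[(S3)] The cohomology of $\Omega(N)\otimes_{\Omega(B)}\RR$ is $H^*(P_N;\R)$. This is the Eilenberg--Moore theorem for the fibration $P_B\to B$, which is homotopy equivalent to the diagonal map.
\end{itemize}

\begin{proposition}\label{pr:comp}
For every admissible $\EE$ there is an isomorphism
\[
H^q(\EE(E_N))\cong H^q(P_N;\R),\qquad q\ge0.
\]
These isomorphisms are compatible with the inclusions $\EE\subset L^{1+}$.
\end{proposition}
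\begin{proof}
\emph{The sheaves.} For $S=B$ or $N$, let $\CC_S$ be the sheaf on $S$ whose sections over $U$ are the forms on $E_U$ that belong, locally in $U$, to the complexes $\EE(E_{U'})$. Since $|dF|\le\exp(C\ell^{2/3})$, this is a complex of fine sheaves. Its global sections are $\EE(E_S)$.

Consider one of the chosen trivialisations, with fibre $E_b$. By Lemmas \ref{le:triv} and \ref{le:box} and admissibility, $\pi^*$ is a quasi-isomorphism from $\EE(E_b)$ to the complex over any rational sub-box. Passing to direct limits, it is a quasi-isomorphism onto every stalk. The cohomology sheaves of $\CC_S$ are therefore locally constant.

Let $\RR_S$ be the complex of fine sheaves $U\mapsto\Omega(U)\otimes_{\Omega(B)}\RR$ on $S$. If $U$ is a coordinate ball, evaluation at any point of $U$ is a quasi-isomorphism, by (S1). So the cohomology sheaves of $\RR_S$ are locally constant too, and restriction of forms $\RR_B|_N\to\RR_N$ is a quasi-isomorphism.

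\emph{A map between them.} Let $\A$ be the complex $L^{\infty-}(E)$, which is a Fr\'echet differential graded algebra. Let $\A'$ consist of the forms $\alpha_s+ds\wedge\beta_s$, where $\alpha$ and $\beta$ are smooth maps $[0,1]\to\A$. Evaluation at $s=0$ and at $s=1$ are surjective quasi-isomorphisms $\A'\to\A$. They induce the same map in cohomology, as one sees by integrating in $s$.

Replace $X$ by $sX$ in (\ref{sde}). The resulting end-point maps $F_s$ depend smoothly on $(s,x)$, and all their derivatives, including Malliavin derivatives, have all moments \cite{IW}. Pull-back by $(s,e)\mapsto F_s(e)$ is thus a morphism $\Omega(B)\to\A'$. Since $F_0(x,w)=(x,x)$, this morphism lifts the restriction to $\Omega(B)$ of
\begin{equation}\label{const}
\RR\xrightarrow{\ \varpi\ }\Omega(M)\longrightarrow\A .
\end{equation}
Extend the lift by (S2), and evaluate at $s=1$. We obtain a morphism $\theta:\RR\to\A$ that extends $F^*$ and agrees with (\ref{const}) in cohomology. By Lemma \ref{le:wiener}, $\theta:\RR\to\EE(E)$ is a quasi-isomorphism. The formula $\omega\otimes z\mapsto F^*\omega\wedge\theta(z)$ localises $\theta$ to a map of complexes of sheaves $\RR_B\to\CC_B$.

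\emph{From global to local.} The mapping cone of this map is bounded below and has locally constant cohomology sheaves. Its hypercohomology is zero, since the sheaves are fine and $\theta$ is a quasi-isomorphism on global sections. Suppose that some cohomology sheaf of the cone is non-zero, and take the one of lowest degree. It is constant, because $B$ is simply connected, so it has a non-zero global section. In the lowest degree these sections form the hypercohomology, which is a contradiction. Hence $\RR_B\to\CC_B$ is a quasi-isomorphism of complexes of sheaves.

\emph{Restriction to $N$.} In the trivialisations (\ref{tub}), the map $\mathbf r^*$ intertwines the two pull-backs from $\EE(E_b)$. It is therefore a quasi-isomorphism on stalks. We now have quasi-isomorphisms of complexes of sheaves on $N$,
\[
\CC_N\xrightarrow{\ \mathbf r^*\ }\CC_B|_N\xleftarrow{\ \theta\ }\RR_B|_N\longrightarrow\RR_N .
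\]
Take hypercohomology and apply (S3). The formulae for the maps do not depend on $\EE$, which gives the compatibility.
\end{proof}

Taking $\EE=L^{1+}$, we assign to each closed form $\phi\in L^{1+}$ on $E_N$ a \emph{class} $[\phi]\in H^*(P_N;\R)$. These cohomology groups are finite dimensional in each degree, by (S3).

\begin{theorem}\label{th:dR}
For every $q\ge0$ and $1<p\le\infty$, the class map is an isomorphism
\[
H^q\big(L^{p-}(E_N)\big)\longrightarrow H^q(P_N;\R).
\]
If $1<p'<p<\infty$, the class map is continuous on the closed forms in $L^p$. A closed form $\phi\in L^p$ of degree $q\ge1$ with $[\phi]=0$ can be written as $d\psi$, with $\|\psi\|_{p'}\le C\|\phi\|_p$.
\end{theorem}
\begin{proof}
The first assertion is a case of Proposition \ref{pr:comp}. With its graph seminorms, $L^{p-}(E_N)$ is a complex of Fr\'echet spaces. The image of $d$ has finite codimension in the kernel, so it is closed. This gives the continuity, and the open mapping theorem gives the estimate.
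\end{proof}

\section{The conformal factor}
We now find one weight that absorbs the losses of all the operators in $\TT$. Normalise the measure on $\mathcal Y$ to have mass one. The first step is a form of the factorisation argument of Maurey and Rubio de Francia; see \cite[Chapter VI]{GR}.

\begin{lemma}\label{le:maurey}
Let $T$ be tame and $0<b<a$. There are constants $C_t$, for the integers $t\ge2a$, with the following property. For every $f\ge1$ in $L^{\infty-}$ there is $g\ge0$ such that $\|g\|_t\le C_t\|f\|_t^{b/a}$ for all these $t$, and
\[
\int|T\phi|^2f^b\le\int|\phi|^2g^a,\qquad\phi\in L^{1+}.
\]
\end{lemma}
\begin{proof}
Write $I(\phi)=\int|T\phi|^2f^b$ and $p_t=2t/(t-a)$. Since $2t/(t-b)<p_t$, H\"older's inequality and tameness give $I(\phi)\le C\|f\|_t^b\|\phi\|_{p_t}^2$. Apply this to a combination of finitely many bounded forms $\phi_i$ with independent standard Gaussian coefficients, and average. This gives
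\begin{equation}\label{sq}
\sum_iI(\phi_i)\le C_t'\|f\|_t^b\,\Big\|\sum_i|\phi_i|^2\Big\|_{p_t/2}.
\end{equation}
Put $\kappa_t=2^tC_t'\|f\|_t^b$, and define a seminorm on $L^\infty$ by
\[
\mathcal P(\alpha)=\inf\Big\{\sum_t\kappa_t\|\alpha_t\|_{p_t/2}:\ |\alpha|\le\sum_t\alpha_t\Big\}.
\]
The sums here are finite, and $0\le\alpha_t\in L^\infty$.

Suppose that $\sum_i|\phi_i|^2\le\sum_t\alpha_t$. Split $\phi_i$ into the pieces $\phi_{i,t}=\phi_i\alpha_t/\sum_{t'}\alpha_{t'}$. Then $\sum_i|\phi_{i,t}|^2\le\alpha_t$. The triangle inequality, (\ref{sq}) and the Cauchy--Schwarz inequality now yield
\[
\sum_iI(\phi_i)\le\mathcal P\Big(\sum_i|\phi_i|^2\Big).
\]
It follows that
\[
\alpha\mapsto\inf_{(\phi_i)}\Big\{\mathcal P\Big(\alpha+\sum_i|\phi_i|^2\Big)-\sum_iI(\phi_i)\Big\}
\]
is finite and sublinear. By the Hahn--Banach theorem it dominates a linear functional $\Lambda$. We have $|\Lambda|\le\mathcal P$, and $I(\phi)\le\Lambda(|\phi|^2)$ for bounded $\phi$. The first property shows that $\Lambda$ is integration against a function $v$ with $\|v\|_{t/a}\le\kappa_t$ for every $t$. Take $g=|v|^{1/a}$. Truncation and Fatou's lemma extend the inequality to all $\phi\in L^{1+}$.
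\end{proof}

\begin{proposition}\label{pr:weight}
There is $c\ge1$ in $L^{\infty-}(\mathcal Y)$ such that every $T\in\TT$ is bounded from $L^2(c^a)$ to $L^2(c^b)$, for all rational $0<b<a$.
\end{proposition}
\begin{proof}
List the triples $(T_i,a_i,b_i)$, $i\ge1$, with repetitions if necessary, so that $2a_i\le i$. Let $C_{i,t}$, $t\ge i$, be the constants of Lemma \ref{le:maurey}. Since $b_i<a_i$, we can choose numbers $\beta_t\ge1$, $t\ge1$, with
\[
2+\sum_{i\le t}C_{i,t}\,\beta_t^{\,b_i/a_i}\le\beta_t .
\]
Put $\varepsilon_i=2^{-i}/\beta_i$ and $\mathcal K=\{f\ge1:\|f\|_t\le\beta_t\text{ for all }t\}$.

For $f\in\mathcal K$, let $g_i$ be the functions supplied by the lemma, and set $f^+=1+\sum_i\varepsilon_ig_i$. For $i>t$ we have $\|g_i\|_t\le\|g_i\|_i\le\beta_i$. Hence $f^+\in\mathcal K$. Moreover, $g=f^+$ satisfies
\begin{equation}\label{pair}
\int|T_i\phi|^2f^{b_i}\le\varepsilon_i^{-a_i}\int|\phi|^2g^{a_i}\qquad\text{for all $i$ and $\phi$.}
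\end{equation}

Let $\Gamma$ be the set of pairs $(\log f,\log g)$ with $f,g\in\mathcal K$ satisfying (\ref{pair}). It is convex, by H\"older's inequality and interpolation with change of measure \cite{SW}. It is bounded in $L^2\times L^2$. It is also closed there: for bounded $\phi$, pass to the limit along an almost surely convergent subsequence, using Fatou's lemma on the left and uniform integrability on the right, and then truncate as before. So $\Gamma$ is weakly compact.

Let $f_0=1$ and $f_{j+1}=f_j^+$. The pairs
\[
\frac1J\sum_{j=0}^{J-1}(\log f_j,\log f_{j+1})
\]
belong to $\Gamma$. Their two components differ by $J^{-1}\log f_J$, which tends to zero in $L^2$. A weak limit point therefore has the form $(\log c,\log c)$, and this $c$ is as required.
\end{proof}

\section{The Hodge theorem}
Let $c\ge1$ be a function on $E_N$ with all moments. Dividing the inner product on the tangent spaces by $c$ gives the Hilbert spaces
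\[
L^2_c\Omega^q=\Big\{q\text{-forms }\phi:\ \int|\phi|^2c^q\,d\nu_N<\infty\Big\}.
\]
Give $d$ the domain $\{\phi\in L^2_c\Omega^q:d\phi\in L^2_c\Omega^{q+1}\}$. It is then closed. It is densely defined, because its domain contains the restrictions of the smooth compactly supported forms on each $M\times H_m$. We thus have a Hilbert complex in the sense of \cite{BL}. Let $d_c^*$ be the adjoint of $d$, and $\Delta_c=dd_c^*+d_c^*d$ the self-adjoint Laplacian.

\begin{theorem}\label{th:main}
Let $M$ be any compact, connected and simply connected Riemannian manifold, let $X$ and $N$ be as in the Introduction, and let $\varepsilon>0$. There is a function $c\ge1$ on $E_N$, with all moments and with $\nu_N(c\ne1)<\varepsilon$, such that the following hold for every $q\ge0$.
\begin{itemize}
\item[\textup{(i)}] The class map is an isomorphism $\ker\Delta_c^q\to H^q(P_N;\R)$.
\item[\textup{(ii)}] The images of $d$ and $d_c^*$ are closed, and
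\[
L^2_c\Omega^q=\image(d)\oplus\ker\Delta_c^q\oplus\image(d_c^*).
\]
\item[\textup{(iii)}] The spectrum of $\Delta_c^q$ lies in $\{0\}\cup[\lambda_q,\infty)$ for some $\lambda_q>0$.
\end{itemize}
In particular, this holds for the based and for the free loop space of $M$.
\end{theorem}
\begin{proof}
Take $c$ from Proposition \ref{pr:weight}. For small $\varepsilon'>0$, replacing $c$ by $\max(1,\varepsilon'c)$ changes each weighted norm to an equivalent one. So we may assume that $\nu_N(c\ne1)<\varepsilon$.

We show that the class map is an isomorphism on the cohomology of the Hilbert complex. It is onto, because by Theorem \ref{th:dR} every class has a representative in $L^{\infty-}$. In degree $0$ it is injective, by Proposition \ref{pr:comp} for $L^{1+}$. For $q\ge1$ consider
\[
\EE_q=\bigcap_{0<b<q}L^2(c^b).
\]
This space is admissible, by Proposition \ref{pr:weight}, and
\[
L^2(c^q)\subset\EE_q\subset L^2(c^{q-1}).
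\]
Let $\phi\in L^2_c\Omega^q$ be closed, with $[\phi]=0$. Proposition \ref{pr:comp}, applied to $\EE_q$, gives $\phi=d\psi$ with $\psi\in\EE_q$. Then $\psi\in L^2_c\Omega^{q-1}$, which proves injectivity.

The cohomology of the Hilbert complex is therefore finite dimensional in each degree. It follows that $d$ has closed range in each degree. Assertions (i)--(iii) are the standard consequences of this \cite[Section 2]{BL}.
\end{proof}

For example, take any Riemannian metric on the sphere $S^n$, $n\ge2$. The harmonic $q$-forms of $\Delta_c$ for the based loop space form a line when $n-1$ divides $q$, and vanish otherwise.

We turn to the unmodified Laplacian $\Delta$, for which $c=1$. Write $\mathbf H^q=\ker\Delta^q$, and let $\mathsf H$ be the orthogonal projection onto $\mathbf H^q$.

\begin{theorem}\label{th:plain}
For every $q\ge0$ the following hold.
\begin{itemize}
\item[\textup{(i)}] $[\mathsf H\phi]=[\phi]$ for every closed $\phi\in L^2$, and the class map $\mathbf H^q\to H^q(P_N;\R)$ is onto.
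\item[\textup{(ii)}] If $\phi$ is closed and lies in $L^p$ for some $p>2$, then $\mathsf H\phi$ depends only on $[\phi]$. These projections form a subspace of $\mathbf H^q$ isomorphic to $H^q(P_N;\R)$. This subspace contains every harmonic $q$-form that lies in some $L^p$ with $p>2$.
\item[\textup{(iii)}] For $q=0,1$, the class map $\mathbf H^q\to H^q(P_N;\R)$ is an isomorphism.
\end{itemize}
\end{theorem}
\begin{proof}
If $\phi\in L^2$ is closed, then $\phi-\mathsf H\phi$ is an $L^2$ limit of exact forms. So (i) follows from the continuity and surjectivity in Theorem \ref{th:dR}.

Suppose that $\phi\in L^p$ is closed, with $p>2$, and that $[\phi]=0$. If $q=0$, then $\phi=0$. Otherwise $\phi=d\psi$ with $\psi\in L^2$, and so $\mathsf H\phi=0$. Together with (i), this gives (ii).

In (iii), only injectivity for $q=1$ remains. If $\phi\in\mathbf H^1$ and $[\phi]=0$, then $\phi=df$ with $f\in L^{2-}$. The truncations $f_j=\max(-j,\min(f,j))$ lie in $L^2$. By the chain rule on slices, $df_j\to\phi$ in $L^2$. Since $\phi$ is orthogonal to each $df_j$, it is zero.
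\end{proof}

\begin{remark}
The conformal factor cannot in general be omitted from Theorem \ref{th:main}, nor can $p'=p=2$ be allowed in Theorem \ref{th:dR}. To see this, take a gradient system and a smooth cylindrical function $f$ of the path $\sigma$. Let $\paral_t$ now denote stochastic parallel translation. Let $g$ be the step function of mean zero such that
\[
df(v)=\int_0^1\langle g_t,d(\paral_t^{-1}v_t)\rangle\qquad\text{whenever }v_0=v_1=0 .
\]
The gradient of $f$ in the Bismut tangent space of the pinned path space has norm $\|g\|_{L^2[0,1]}$.

Conditionally on $\sigma$, the derivative $v=d\sigma(h)$ solves a linear It\^o equation with bounded coefficients, driven by the redundant noise \cite{ELL}. The It\^o isometry therefore gives
\[
\int|d(f\circ\sigma)|^2\,d\nu_b\le C\int\|g\|_{L^2[0,1]}^2\,d\nu_b ,
\]
where the derivative on the left is taken along $E_b$. This holds for almost every $b$, and then for every $b$ by the continuity argument following Corollary \ref{co:tail}. A spectral gap for $\Delta$ on functions would thus imply the Poincar\'e inequality for the Brownian bridge. That inequality fails for the manifolds of \cite{Eb}.
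\end{remark}

\begin{thebibliography}{99}
\bibitem{Ai} S. Aida, \emph{Vanishing of one-dimensional $L^2$-cohomologies of loop groups}, J. Funct. Anal. 261 (2011), 2164--2213; arXiv:1108.5564.
\bibitem{AV} H. Airault and J. Van Biesen, \emph{G\'eom\'etrie riemannienne en codimension finie sur l'espace de Wiener}, C. R. Acad. Sci. Paris S\'er. I 311 (1990), 125--130.
\bibitem{BL} J. Br\"uning and M. Lesch, \emph{Hilbert complexes}, J. Funct. Anal. 108 (1992), 88--132.
\bibitem{Dr} B. K. Driver, \emph{A Cameron--Martin type quasi-invariance theorem for Brownian motion on a compact Riemannian manifold}, J. Funct. Anal. 110 (1992), 272--376.
\bibitem{Eb} A. Eberle, \emph{Absence of spectral gaps on a class of loop spaces}, J. Math. Pures Appl. 81 (2002), 915--955.
\bibitem{ELL} K. D. Elworthy, Y. Le Jan and X.-M. Li, \emph{On the geometry of diffusion operators and stochastic flows}, Lecture Notes in Math. 1720, Springer, 1999.
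\bibitem{EL} K. D. Elworthy and X.-M. Li, \emph{An $L^2$ theory for differential forms on path spaces I}, J. Funct. Anal. 254 (2008), 196--245.
\bibitem{EY} K. D. Elworthy and Y. Yang, \emph{The vanishing of $L^2$ harmonic one-forms on based path spaces}, arXiv:1204.0120.
\bibitem{FF1} S. Fang and J. Franchi, \emph{A differentiable isomorphism between Wiener space and path group}, S\'eminaire de Probabilit\'es XXXI, Springer, 1997, 54--61.
\bibitem{FF2} S. Fang and J. Franchi, \emph{De Rham--Hodge--Kodaira operator on loop groups}, J. Funct. Anal. 148 (1997), 391--407.
\bibitem{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational homotopy theory}, Springer, 2001.
\bibitem{FV} P. K. Friz and N. B. Victoir, \emph{Multidimensional stochastic processes as rough paths}, Cambridge University Press, 2010.
\bibitem{GR} J. Garc\'ia-Cuerva and J. L. Rubio de Francia, \emph{Weighted norm inequalities and related topics}, North-Holland, 1985.
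\bibitem{Gr} L. Gross, \emph{Potential theory on Hilbert space}, J. Funct. Anal. 1 (1967), 123--181.
\bibitem{IW} N. Ikeda and S. Watanabe, \emph{Stochastic differential equations and diffusion processes}, 2nd ed., North-Holland, 1989.
\bibitem{KS} T. Kazumi and I. Shigekawa, \emph{Differential calculus on a submanifold of an abstract Wiener space, I}, in Stochastic analysis on infinite dimensional spaces, Longman, 1994.
\bibitem{Ku1} S. Kusuoka, \emph{De Rham cohomology of Wiener--Riemannian manifolds}, Proc. Internat. Congress Math. (Kyoto, 1990), 1075--1082.
\bibitem{Ku2} S. Kusuoka, \emph{Analysis on Wiener spaces II. Differential forms}, J. Funct. Anal. 103 (1992), 229--274.
\bibitem{Le1} R. L\'eandre, \emph{Cohomologie de Bismut--Nualart--Pardoux et cohomologie de Hochschild enti\`ere}, S\'eminaire de Probabilit\'es XXX, Springer, 1996, 68--99.
\bibitem{Le2} R. L\'eandre, \emph{Stochastic Adams theorem for a general compact manifold}, MSRI preprint 1998-022.
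\bibitem{Sh} I. Shigekawa, \emph{De Rham--Hodge--Kodaira's decomposition on an abstract Wiener space}, J. Math. Kyoto Univ. 26 (1986), 191--202.
\bibitem{SW} E. M. Stein and G. Weiss, \emph{Interpolation of operators with change of measures}, Trans. Amer. Math. Soc. 87 (1958), 159--172.
\bibitem{Su} H. Sugita, \emph{Positive generalized Wiener functions and potential theory over abstract Wiener spaces}, Osaka J. Math. 25 (1988), 665--696.
\end{thebibliography}
\end{document}
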